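\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\tim}{\widehat{\otimes}}
\newcommand{\cat}{\smallfrown}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Uniform quotients of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a separable Banach space with trivial type. Assuming that the Szlenk index of $X$, or its analogue for the weak topology of $B_X$, exceeds $\omega$, we prove that every separable Banach space is a uniform quotient of $X$. In particular, every separable Banach space is a uniform quotient of $c_0$. The quotient map can be taken to be Lipschitz and arbitrarily close to co-Lipschitz. It follows that a separable Banach lattice either admits an equivalent norm with property $(\beta)$ or has every separable Banach space as a uniform quotient.
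\end{abstract}

\maketitle

\section{Introduction}

Nonlinear quotients of Banach spaces were introduced by Bates, Johnson, Lindenstrauss, Preiss, and Schechtman \cite{BJLPS}. A uniformly continuous map $f:X\to Y$ is a \emph{uniform quotient map} if for every $r>0$ there exists $\delta>0$ such that $f(B(x,r))\supset B(f(x),\delta)$ for all $x\in X$. It is a \emph{Lipschitz quotient map} if it is Lipschitz and $\delta$ can be taken proportional to $r$. It was shown in \cite{BJLPS} that a uniform quotient of a superreflexive space $X$ is a linear quotient of an ultrapower of $X$, and that a Lipschitz quotient of an Asplund space is Asplund. Neither theorem restricts the uniform quotients of $c_0$, and the problem of determining them has remained open. To our knowledge, it was not known whether they include $\ell_1$, or even $\ell_2$. This paper solves that problem.

The closest earlier results are of two kinds. On the side of flexibility, Johnson, Lindenstrauss, Preiss, and Schechtman \cite{JLPS} proved that a separable space containing $\ell_1$ has every separable Banach space as a Lipschitz quotient. Also, Ribe's reflexive space \cite{R} is uniformly homeomorphic to a space with $\ell_1$ as a linear quotient. In both cases the domain has Szlenk index greater than $\omega$. On the side of rigidity, Lima and Randrianarivony \cite{LR} discovered that property $(\beta)$ of Rolewicz obstructs uniform quotient maps. Dilworth, Kutzarova, and Randrianarivony \cite{DKR} then showed that the existence of an equivalent norm with $(\beta)$ passes to uniform quotients of separable spaces.

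None of these results applies to $c_0$, and there were reasons to expect rigidity there. Linear quotients of $c_0$ embed into $c_0$ \cite{JZ}. Moreover, the condition $Sz(X)\leqslant\omega$ and the summability of the Szlenk index are preserved by uniform homeomorphisms \cite{GKL}. A recent account of this area is \cite{BL}.

Our construction resembles the method by which Causey and Dilworth \cite{CD} estimate the Szlenk index of higher tensor products from below. They first build a tree out of finite dimensional structure alone, gaining depth from additional tensor factors. Only then do they attach to each node a weakly null direction, taken from one more infinite dimensional factor \cite[Lemmas 5.3 and 5.4]{CD}. Local structure is thereby promoted to asymptotic structure of the same depth.

We use two analogous steps to build quotient maps. A tensor power of a finite dimensional $\ell_\infty$ space steers a point in a finite metric tree, each factor providing one more step. The edges of that tree are then labelled by members of a weak$^*$-null family, and the labels name vectors of the target space. In the linear theory, the two kinds of structure have to be multiplied together in a tensor product. For Lipschitz maps it is enough that they sit side by side, and this is why the construction fits inside $c_0$.

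Two ideas are borrowed. Mapping first to a metric tree, and using $\ell_1$-like directions to make room for new branches, comes from \cite{JLPS}. Recording a vertex so that its older edges receive larger coordinates is the device behind the embeddings of trees in \cite{BKL}.

Our main theorem is proved in Section~\ref{sec:main}. In its statement, $Sz_w(X)$ is the analogue of the Szlenk index for $B_X$ with the weak topology, defined in Section~\ref{sec:asymptotic}. For reflexive $X$ it equals $Sz(X^*)$.

\begin{theorem}\label{m1}
Let $X$ be a separable Banach space with trivial type such that $Sz(X)>\omega$ or $Sz_w(X)>\omega$. Let $Y$ be any separable Banach space, and let $\kappa:(0,\infty)\to(0,1]$ be non-decreasing with $\lim_{r\to0}\kappa(r)=0$. Then there exists a Lipschitz map $f:X\to Y$ such that
\[
f(B(x,r))\supset B(f(x),\kappa(r)r)\qquad\text{for all }x\in X\text{ and }r>0.
\]
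In particular, every separable Banach space is a uniform quotient of $c_0$, of Tsirelson's space, and of the dual of Tsirelson's space.
\end{theorem}

The condition on $\kappa$ is the best possible, since $\ell_1$ is not a Lipschitz quotient of the Asplund space $c_0$.

For two large classes of spaces, the theorem shows that property $(\beta)$ is the only obstruction to universality.

\begin{theorem}\label{m2}
Let $X$ be a separable Banach space which is either a Banach lattice or a reflexive space with trivial type. The following are equivalent.
\begin{enumerate}
\item Every separable Banach space is a uniform quotient of $X$.
\item Some non-reflexive Banach space is a uniform quotient of $X$.
\item $X$ admits no equivalent norm with property $(\beta)$.
\item $Sz(X)>\omega$ or $Sz_w(X)>\omega$.
\end{enumerate}
\end{theorem}

We do not know whether the assumption of trivial type can be removed from these theorems. It is automatic for tensor products, and the lower estimates of \cite{CD} lead to the following.

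\begin{corollary}\label{m3}
If $N\geqslant3$ and $X_1,\ldots,X_N$ are separable, infinite dimensional Banach spaces, then every separable Banach space is a uniform quotient of $X_1\tim_\pi\ldots\tim_\pi X_N$ and of $X_1\tim_\ee\ldots\tim_\ee X_N$.
\end{corollary}

\section{Tensor products and metric trees}

Scalars are real, and $B(x,r)$ is the closed ball with center $x$ and radius $r$. A Banach space has \emph{trivial type} if it contains the spaces $\ell_1^m$, $m\in\nn$, uniformly. In that case it contains them with distortion at most $2$, and so does each of its finite codimensional subspaces. A space has trivial type if and only if its dual does \cite{Gi}.

Fix a finite set $V$ and $n\in\nn$, and let $\Lambda=V\cup\{*\}$, where $*\notin V$. The space $\ell_\infty(\Lambda^n)$ is the $n$-fold injective tensor power of $\ell_\infty(\Lambda)$. For $w\in\ell_\infty(\Lambda^n)$ and $0\leqslant k\leqslant n$, let $E_kw$ be the function obtained by averaging $w$ over its last $n-k$ variables, and let $|w|_k=\|E_kw\|_\infty$. Then
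\[
|w|_0\leqslant|w|_1\leqslant\ldots\leqslant|w|_n=\|w\|_\infty.
\]
For $1\leqslant k\leqslant n$ and $v\in V$, let $\chi_{k,v}(\xi)$ be $1$ if $\xi_k=v$, $-1$ if $\xi_k=*$, and $0$ otherwise. Define
\[
W_{k,v}=\{w\in\ell_\infty(\Lambda^n): E_kw-E_{k-1}w-\chi_{k,v}\text{ takes values in }2\mathbb{Z}\}.
\]

\begin{lemma}\label{tensor}
Fix $1\leqslant k\leqslant n$ and $v\in V$.
\begin{enumerate}
\item For any $w\in\ell_\infty(\Lambda^n)$, there exists $w'$ such that $\|w'\|_\infty\leqslant2$, $|w'|_{k-1}=0$, and $w+w'\in W_{k,v}$.
\item If $w\in W_{k,v}$ and $w'\in W_{k,v'}$ with $v'\neq v$, then $|w-w'|_k\geqslant|w-w'|_{k-1}+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The function $\zeta=\frac12(E_kw-E_{k-1}w-\chi_{k,v})$ depends only on $\xi_1,\ldots,\xi_k$, and its sum over $\xi_k$ is zero. A real vector with sum zero is within distance $1$, in the supremum norm, of an integer vector with sum zero: take the successive differences of the integer parts of its partial sums. Apply this for each $(\xi_1,\ldots,\xi_{k-1})$. We obtain an integer valued function $\zeta'$ of $\xi_1,\ldots,\xi_k$ with $E_{k-1}\zeta'=0$ and $\|\zeta'-\zeta\|_\infty\leqslant1$. Take $w'=2(\zeta'-\zeta)$.

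$(ii)$ Fix $\xi_1,\ldots,\xi_{k-1}$ at which $|E_{k-1}(w-w')|$ is maximal. As a function of $\xi_k$, $(E_k-E_{k-1})(w-w')$ is integer valued, has sum zero, and is odd at $v$. It therefore takes a value at least $1$ and a value at most $-1$. At one of these two places, $|E_k(w-w')|\geqslant|w-w'|_{k-1}+1$.
\end{proof}

A \emph{finite metric tree} $(S,d)$ is obtained from a finite, connected, acyclic graph by replacing each edge with an interval of length $1$ and using the path metric. The segment joining $a$ to $b$ is denoted by $[a,b]$. A \emph{subtree} is a non-empty, closed, connected subset. Each subtree $A$ has a nearest point projection $P_A$, and $P_Aa$ is the unique $p\in A$ with $[p,a]\cap A=\{p\}$. We write $d_H$ for the Hausdorff distance.

\begin{proposition}\label{tree}
Let $S$ be a finite metric tree.
\begin{enumerate}
\item Any $1$-Lipschitz map from a subset of a pseudometric space into $S$ has a $1$-Lipschitz extension to the whole space.
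\item For subtrees $A,A'$ and points $a,a'\in S$,
\[
d(P_Aa,P_{A'}a')\leqslant\max\{d(a,a'),d_H(A,A')\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ The space $S$ is geodesic and compact, and finitely many pairwise intersecting subtrees have a common point. Hence $S$ is hyperconvex, and the map can be extended one point at a time \cite{AP}.

$(ii)$ Let $p=P_Aa$ and $p'=P_{A'}a'$, and assume $p\neq p'$. If $[p,a]$ and $[p,p']$ have more than one common point, then $[p,p']$ leaves $A$ at $p$. Thus $p=P_Ap'$ and $d(p,p')\leqslant d_H(A,A')$. The same bound holds if $[p',a']$ and $[p',p]$ have more than one common point. In the remaining case, $[a,p]\cup[p,p']\cup[p',a']=[a,a']$, so $d(p,p')\leqslant d(a,a')$.
\end{proof}

We will use one particular tree. Let $V_n$ be the set of strictly increasing sequences in $\{1,\ldots,n\}$, including the empty sequence $\varnothing$. We identify each such sequence with its set of terms. Let $S_n$ be the finite metric tree with vertex set $V_n$ in which $v$ is joined to each $v\cat i\in V_n$. We call $i$ the \emph{date} of this edge.

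A segment $[\varnothing,a]$ meets the interior of at most one edge with date $i$. If it meets the interior of the edge from $v$ to $v\cat i$, we let $\lambda_i(a)=d(v,a)$. If there is no such edge, we let $\lambda_i(a)=0$. Each $\lambda_i$ is $1$-Lipschitz, and $m_i(a)=\min\{1,\lambda_i(a)\}$ is the length of the part of $[\varnothing,a]$ which has date $i$. Consequently, for $a,b\in S_n$ and $\delta\geqslant0$,
\begin{equation}\label{mass}
\sum_{i=1}^n|m_i(a)-m_i(b)|\leqslant d(a,b)
\qquad\text{and}\qquad
\sum_{i:\lambda_i(a)\leqslant\delta}m_i(a)\leqslant\delta.
\end{equation}
For the first inequality, compare $a$ and $b$ with the last common point of $[\varnothing,a]$ and $[\varnothing,b]$. For the second, note that the parts being counted lie within distance $\delta$ of $a$.

To \emph{shorten $a$ by $\delta$} means to replace it with the point $b\in[\varnothing,a]$ at distance $\min\{\delta,d(\varnothing,a)\}$ from $a$. This point satisfies
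\begin{equation}\label{short}
\lambda_i(b)=\max\{0,\lambda_i(a)-\delta\}\qquad(1\leqslant i\leqslant n).
\end{equation}

\section{Asymptotic properties}\label{sec:asymptotic}

In this section, $(Z,Z')$ denotes either of the dual pairs $(X^*,X)$ and $(X,X^*)$, and $Z$ carries the topology $\sigma(Z,Z')$. For $K\subset B_Z$ and $\ee>0$, let $s_\ee(K)$ consist of those $z\in K$ each of whose neighborhoods meets $K$ in a set of diameter greater than $\ee$. Let $s_\ee^m$ be the $m^{th}$ iterate of this operation, and consider the condition
\begin{equation}\label{index}
\text{there exists }\ee>0\text{ such that }s_\ee^m(B_Z)\neq\varnothing\text{ for all }m\in\nn.
\end{equation}
For $Z=X^*$, this says that the Szlenk index satisfies $Sz(X)>\omega$, where we include the case in which $X$ is not Asplund. We write $Sz_w(X)>\omega$ if \eqref{index} holds for $Z=X$. Both conditions are isomorphic invariants and pass from a subspace to the whole space.

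The first part of the next lemma is a variant of \cite[Proposition 5.2]{CD}.

\begin{lemma}\label{select}
\begin{enumerate}
\item Let $(z_\gamma)$ be a bounded, $\sigma(Z,Z')$-null net with $\|z_\gamma\|\geqslant c>0$. Let $E\subset Z$ and $F\subset Z'$ be finite dimensional subspaces, and let $\delta>0$. Then there exist $\gamma$, $z\in Z$ annihilating $F$, and $z'\in Z'$ annihilating $E$, such that
\[
\|z-z_\gamma\|\leqslant\delta,\qquad\langle z,z'\rangle=1,\qquad\|z'\|\leqslant3/c.
\]
\item Suppose that $X$ has trivial type. Let $E\subset X$ and $F\subset X^*$ be finite dimensional subspaces, and let $\Omega$ be a finite set. Then there exist an operator $Q:X\to\ell_\infty(\Omega)$ and a finite dimensional subspace $U\subset X$ annihilated by $F$, such that
\[
\|Q\|\leqslant1,\qquad Q|_E=0,\qquad Q(7B_U)\supset B_{\ell_\infty(\Omega)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $e_\gamma\in E$ be a nearest point to $z_\gamma$. Passing to a subnet, assume that $e_\gamma\to e$ in norm and $\|z_\gamma-e_\gamma\|\to\rho$. Lower semicontinuity of the norm gives $\|e\|\leqslant\rho$, whence $c\leqslant2\rho$. The distance from $z_\gamma$ to the annihilator of $F$ tends to zero. Therefore there exist $\gamma$ and $z$ annihilating $F$ with $\|z-z_\gamma\|\leqslant\delta$ and $\dist(z,E)>c/3$. Since $E$ is $\sigma(Z,Z')$-closed, $\dist(z,E)$ is the supremum of $\langle z,z'\rangle$ over those $z'\in B_{Z'}$ which annihilate $E$. This yields $z'$.

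$(ii)$ Enlarge $E$ so that $\|\phi\|\leqslant2\|\phi|_E\|$ for all $\phi\in F$. Since $E^\perp$ has trivial type, it contains functionals $(\psi_\xi)_{\xi\in\Omega}$ of norm at most $1$ such that $\|\sum a_\xi\psi_\xi\|\geqslant\frac12\sum|a_\xi|$ for all scalars $a_\xi$. Let $Qx=(\psi_\xi(x))_{\xi\in\Omega}$.

For $\psi\in E^\perp$ and $\phi\in F$, we have $\|\phi\|\leqslant2\|\psi-\phi\|$, and so $\|\psi\|\leqslant3\|\psi-\phi\|$. Hence $\|\psi|_{F_\perp}\|=\dist(\psi,F)\geqslant\|\psi\|/3$. The adjoint of $Q|_{F_\perp}$ is thus bounded below by $1/6$, so $Q(7B_{F_\perp})\supset B_{\ell_\infty(\Omega)}$. Choose a preimage in $7B_{F_\perp}$ of each extreme point of $B_{\ell_\infty(\Omega)}$, and let $U$ be their span.
\end{proof}

Let $\NN_n=\bigcup_{k=1}^n\nn^k$. We write $|h|$ for the length of a sequence $h$, $h|i$ for its initial segment of length $i$, and $t\preceq h$ if $t$ is an initial segment of $h$. Let $\Omega_n=(V_n\cup\{*\})^n$. For $C\geqslant1$, an \emph{$(n,C)$-system} in $X$ consists of the following objects.
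\begin{enumerate}[label=(\alph*)]
\item A biorthogonal family $(x_t,x_t^*)_{t\in\NN_n}$ with $\|x_t\|,\|x_t^*\|\leqslant C$, such that $(x_t^*(x))_{t\in\NN_n}\in c_0(\NN_n)$ for every $x\in X$. In addition, one of the following holds for all $h\in\NN_n$ and $1\leqslant i\leqslant|h|$:
\[
\text{(A)}\quad\Bigl\|\sum_{l=i}^{|h|}x_{h|l}\Bigr\|\leqslant C,
\qquad\qquad
\text{(B)}\quad\Bigl\|\sum_{l=i}^{|h|}x^*_{h|l}\Bigr\|\leqslant C.
\]
\item An operator $Q:X\to\ell_\infty(\Omega_n)$ and a finite dimensional subspace $U\subset X$ such that $\|Q\|\leqslant1$, $Q(CB_U)\supset B_{\ell_\infty(\Omega_n)}$, and $Qx_t=0$ and $x_t^*|_U=0$ for all $t\in\NN_n$.
\end{enumerate}
The \emph{vectors} of the system are the $x_t$ and the members of $U$. Its \emph{functionals} are the $x_t^*$ and the coordinates of $Q$. A collection of systems is \emph{independent} if the functionals of each of them annihilate the vectors of all of the others.

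In $c_0$, one obtains independent systems by using disjoint sets of coordinates. The general case is as follows.

\begin{proposition}\label{systems}
Let $X$ be a separable Banach space with trivial type such that $Sz(X)>\omega$ or $Sz_w(X)>\omega$. There exists $C\geqslant1$ such that for any countable family $(n_\alpha)$ of positive integers, $X$ admits an independent collection $(\Sigma_\alpha)$ in which $\Sigma_\alpha$ is an $(n_\alpha,C)$-system.
\end{proposition}

\begin{proof}
Fix $Z$ and $\ee$ as in \eqref{index}, and let $C=\max\{7,6/\ee\}$. There are countably many choices to make: a pair $(Q,U)$ for each $\alpha$, and a pair $(x_t,x_t^*)$ for each $\alpha$ and each $t\in\NN_{n_\alpha}$. List them in one sequence so that each node appears after its proper initial segments. Fix a dense sequence in $X$.

At the $j^{th}$ step, we require that the new functionals annihilate all earlier vectors and the first $j$ terms of the dense sequence. We also require that all earlier functionals annihilate the new vectors. These requirements involve only finite dimensional subspaces of $X$ and $X^*$. They imply biorthogonality, independence, and the orthogonality relations in (b). Together with boundedness, they also imply the $c_0$ condition in (a).

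The pairs $(Q,U)$ are supplied by Lemma~\ref{select}$(ii)$. For the nodes, fix $\alpha$, write $n=n_\alpha$, and fix $a_\varnothing\in s_\ee^n(B_Z)$. Along with the pair at a node $t$ we choose $a_t\in s_\ee^{n-|t|}(B_Z)$. Let $t^-$ be the predecessor of $t$. There is a net in $s_\ee^{n-|t|}(B_Z)$ which converges to $a_{t^-}$ and stays at distance greater than $\ee/2$ from it. Lemma~\ref{select}$(i)$ gives a member $a_t$ of this net, together with $z_t\in Z$ and $z_t'\in Z'$ satisfying the requirements of the step, such that
\[
\|z_t-(a_t-a_{t^-})\|\leqslant1/n,\qquad\langle z_t,z_t'\rangle=1,\qquad\|z_t'\|\leqslant6/\ee.
\]
By telescoping, $\|\sum_{l=i}^{|h|}z_{h|l}\|\leqslant3$ for all $h$ and $i$. If $Z=X$, we let $(x_t,x_t^*)=(z_t,z_t')$ and obtain (A). If $Z=X^*$, we let $(x_t,x_t^*)=(z_t',z_t)$ and obtain (B).
\end{proof}

The following notation allows us to treat (A) and (B) together. Given an $(n,C)$-system, $h\in\NN_n$, and $1\leqslant i\leqslant|h|$, let
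\[
\varphi_{h,i}=x^*_{h|i},\quad u_h=\sum_{l=1}^{|h|}x_{h|l}\quad\text{in case (A)},
\qquad
\varphi_{h,i}=\sum_{l=i}^{|h|}x^*_{h|l},\quad u_h=x_h\quad\text{in case (B)}.
\]
For $x\in X$ and $t\in\NN_n$, let
\[
q(x)=\sup_{h,i}|\varphi_{h,i}(x)|,\qquad N_t(x)=\sup\{\varphi_{h,|t|}(x):t\preceq h\in\NN_n\}.
\]
Then $q$ is a seminorm which vanishes on $U$, and $|N_t(x)-N_t(x')|\leqslant q(x-x')\leqslant C\|x-x'\|$.

\begin{lemma}\label{data}
Fix $x\in X$, $h\in\NN_n$, and $1\leqslant i\leqslant|h|$.
\begin{enumerate}
\item $\|u_h\|\leqslant C$, $q(u_h)\leqslant1$, and $\varphi_{h,i}(u_h)=1$.
\item If $t\in\nn^i$ and $t\neq h|i$, then $N_t(x+cu_h)=N_t(x)$ for every scalar $c$.
\item Only finitely many $t\in\NN_n$ satisfy $N_t(x)>1$.
\item If $|h|<n$, then $\varphi_{h\cat m,i}(x)\to\varphi_{h,i}(x)$ as $m\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By biorthogonality, each $\varphi_{g,l}(u_h)$ is $0$ or $1$, $\varphi_{h,i}(u_h)=1$, and $\varphi_{g,i}(u_h)=0$ when $g|i\neq h|i$. This gives $(i)$ and $(ii)$. If $N_t(x)>1$, then $t$ is an initial segment of one of the finitely many nodes $g$ with $|x_g^*(x)|>1/n$, which gives $(iii)$. Finally, $\varphi_{h\cat m,i}-\varphi_{h,i}$ is either $0$ or $x^*_{h\cat m}$, which gives $(iv)$.
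\end{proof}

\section{The upper estimates}

In this section and the next, we fix an $(n,C)$-system in $X$ and a separable Banach space $Y$. We choose $(y_t)_{t\in\NN_n}\subset B_Y$ so that, whenever $0\leqslant|h|<n$, every point of $B_Y$ is a cluster point of the sequence $(y_{h\cat m})_{m=1}^\infty$. We also enumerate each $\nn^i$ as a sequence, and write $t>t'$ if $t$ comes after $t'$ in this enumeration.

For each $0\leqslant k\leqslant n$, a vector $x$ will determine a point $\pi_k(x)\in S_n$ and a label $\nu_{k,i}(x)\in\nn^i$ for each date $i\leqslant k$. Our map into $Y$ adds up the vectors named by the labels along $[\varnothing,\pi_k(x)]$. The labels do not depend continuously on $x$. We therefore confine $\pi_k(x)$ to a subtree on which a perturbation of size $\delta$ can alter only the labels in the last $\delta$ of this segment.

For $1\leqslant i\leqslant k\leqslant n$, let $\theta_{k,i}=2(k-i+1)$. Let $\nu_{k,i}(x)$ be the last $t\in\nn^i$ such that $N_t(x)>\theta_{k,i}$, or the first member of $\nn^i$ if there is no such $t$. This is well defined by Lemma~\ref{data}$(iii)$. For $0\leqslant k\leqslant n$, $h\in\nn^k$, and $1\leqslant i\leqslant k$, let
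\[
\mu_{h,i}(x)=\max\Bigl\{0,\ \min\bigl\{\varphi_{h,i}(x)-\theta_{k,i},\ \theta_{k,i}-\sup_{t>h|i}N_t(x)\bigr\}\Bigr\}.
\]
For $k<i\leqslant n$, let $\mu_{h,i}=0$. Here $\nn^0=\{\varnothing\}$. These functions are $1$-Lipschitz with respect to $q$. If $\mu_{h,i}(x)>\delta\geqslant0$, then
\begin{equation}\label{margin}
N_{h|i}(x)>\theta_{k,i}+\delta\qquad\text{and}\qquad N_t(x)<\theta_{k,i}-\delta\quad\text{for all }t>h|i.
\end{equation}
In particular, $\mu_{h,i}(x)>0$ implies that $\nu_{k,i}(x)=h|i$.

Let $A_k(x)$ be the closure of
\begin{equation}\label{admissible}
\bigcup_{h\in\nn^k}\{a\in S_n:\lambda_i(a)\leqslant\mu_{h,i}(x)\text{ for all }1\leqslant i\leqslant n\}.
\end{equation}
The set \eqref{admissible} contains $\varnothing$ and is stable under shortening, so $A_k(x)$ is a subtree. Note that $\lambda_i$ vanishes on $A_k(x)$ for $i>k$.

\begin{lemma}\label{stable}
Fix $x,x'\in X$, $0\leqslant k\leqslant n$, and $a\in A_k(x)$.
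\begin{enumerate}
\item $d_H(A_k(x),A_k(x'))\leqslant q(x-x')$.
\item If $k<n$, then $\dist(a,A_{k+1}(x))\leqslant2$.
\item If $\lambda_i(a)>q(x-x')$, then $\nu_{k,i}(x')=\nu_{k,i}(x)$.
\item If $k<n$ and $\lambda_i(a)>2$, then $\nu_{k+1,i}(x)=\nu_{k,i}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ By \eqref{short}, shortening a member of \eqref{admissible} by $q(x-x')$ produces a member of $A_k(x')$. The same is true with $x$ and $x'$ interchanged.

$(ii)$ We may assume that $a$ belongs to the set in \eqref{admissible} indexed by some $h$. Let $\eta>0$. Since $\theta_{k+1,i}=\theta_{k,i}+2$, Lemma~\ref{data}$(iv)$ shows that for large $m$, $\mu_{h\cat m,i}(x)\geqslant\mu_{h,i}(x)-2-\eta$ for all $i$. Hence shortening $a$ by $2+\eta$ produces a member of $A_{k+1}(x)$.

$(iii)$, $(iv)$ If $\lambda_i(a)>\delta\geqslant0$, then by continuity of $\lambda_i$ there exists $h\in\nn^k$ with $\mu_{h,i}(x)>\delta$. Apply \eqref{margin} with $\delta=q(x-x')$ and with $\delta=2$, respectively. In each case both labels equal $h|i$.
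\end{proof}

We now use Lemma~\ref{tensor} with $V=V_n$. Define pseudometrics $D_0\leqslant\ldots\leqslant D_n$ on $X$ by
\[
D_k(x,x')=q(x-x')+12|Qx-Qx'|_k.
\]

\begin{lemma}\label{steer}
There exist maps $\pi_0,\ldots,\pi_n:X\to S_n$ with the following properties.
\begin{enumerate}
\item $\pi_k(x)\in A_k(x)$ and $d(\pi_k(x),\pi_k(x'))\leqslant D_k(x,x')$ for all $x,x'\in X$.
\item If $k<n$, then $d(\pi_{k+1}(x),\pi_k(x))\leqslant8$ for all $x\in X$.
\item If $k<n$ and $v\in V_n\cap A_{k+1}(x)$ is such that $Qx\in W_{k+1,v}$ and $d(\pi_k(x),v)\leqslant6$, then $\pi_{k+1}(x)=v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_0$ be constantly $\varnothing$, and suppose that $\pi_k$ has been defined for some $k<n$. If $x\in X$ and $v\in V_n$ satisfy $Qx\in W_{k+1,v}$ and $d(\pi_k(x),v)\leqslant6$, let $\sigma(x)=v$. By Lemma~\ref{tensor}$(ii)$, there is at most one such $v$ for each $x$. If $\sigma(x)=v\neq v'=\sigma(x')$, the same lemma gives
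\[
d(v,v')\leqslant12+d(\pi_k(x),\pi_k(x'))\leqslant12+D_k(x,x')\leqslant D_{k+1}(x,x').
\]
By Proposition~\ref{tree}$(i)$, $\sigma$ extends to a map $\sigma:X\to S_n$ which is $1$-Lipschitz with respect to $D_{k+1}$. Define
\[
\pi_{k+1}(x)=P_{A_{k+1}(x)}\,P_{B(\pi_k(x),6)}\,\sigma(x).
\]

The Hausdorff distance between $B(\pi_k(x),6)$ and $B(\pi_k(x'),6)$ is at most $D_k(x,x')$. Thus $(i)$ follows from Lemma~\ref{stable}$(i)$ and two applications of Proposition~\ref{tree}$(ii)$. Since $P_{A_{k+1}(x)}$ is $1$-Lipschitz, $\pi_{k+1}(x)$ is within distance $6$ of $P_{A_{k+1}(x)}\pi_k(x)$. The latter point is within distance $2$ of $\pi_k(x)$ by Lemma~\ref{stable}$(ii)$, which gives $(ii)$. Under the hypotheses of $(iii)$, $\sigma(x)=v$ and both projections fix $v$.
\end{proof}

For $0\leqslant k\leqslant n$, define $f_k:X\to Y$ by
\[
f_k(x)=\sum_{i=1}^km_i(\pi_k(x))\,y_{\nu_{k,i}(x)}.
\]

\begin{theorem}\label{upper}
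For all $x,x'\in X$ and $0\leqslant k\leqslant n$,
\begin{enumerate}
\item $\|f_k(x)\|\leqslant k$,
\item $\|f_k(x)-f_k(x')\|\leqslant3q(x-x')+12\|Qx-Qx'\|\leqslant15C\|x-x'\|$,
\item if $k<n$, $\|f_{k+1}(x)-f_k(x)\|\leqslant12$.
\end{enumerate}
In particular, $f_k(x)$ depends only on the values at $x$ of the functionals of the system.
\end{theorem}

\begin{proof}
Item $(i)$ holds because $m_i\leqslant1$. For $(ii)$, let $a=\pi_k(x)$ and $a'=\pi_k(x')$. By Lemma~\ref{stable}$(iii)$ and \eqref{mass},
\begin{align*}
\|f_k(x)-f_k(x')\|&\leqslant\sum_{i=1}^km_i(a)\|y_{\nu_{k,i}(x)}-y_{\nu_{k,i}(x')}\|+\sum_{i=1}^k|m_i(a)-m_i(a')|\\
&\leqslant2q(x-x')+D_k(x,x').
\end{align*}
For $(iii)$, note that $m_{k+1}(a)=0$. The same computation, using Lemma~\ref{stable}$(iv)$, bounds the difference by $2\cdot2+d(\pi_k(x),\pi_{k+1}(x))\leqslant12$.
\end{proof}

\section{The lower estimates}

We show next that, starting from an arbitrary point of $X$, a bounded move appends one edge with a label of our choice. Let $M$ be the linear span of the vectors of the system.

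\begin{theorem}\label{lower}
Fix $0\leqslant k<n$, $x\in X$, $\eta>0$, and $y\in Y$ with $\|y-f_k(x)\|\leqslant1/2$. Then there exists $u\in M$ such that $\|u\|\leqslant6C$ and $\|f_{k+1}(x+u)-y\|<\eta$.
\end{theorem}

\begin{proof}
Let $a=\pi_k(x)$, and let $v\in V_n$ satisfy $d(a,v)\leqslant1/2$. For $i\in v$ we have $\lambda_i(v)\geqslant1$, so $\lambda_i(a)\geqslant1/2$ and therefore $i\leqslant k$. Thus $v'=v\cat(k+1)$ is a vertex of $S_n$, and $d(a,v')\leqslant3/2$.

Since $a\in A_k(x)$, there exists $h\in\nn^k$ such that
\begin{equation}\label{old}
\mu_{h,i}(x)\geqslant\lambda_i(a)-1/4>0\qquad(i\in v).
\end{equation}
Hence $\nu_{k,i}(x)=h|i$ for $i\in v$. By \eqref{mass}, the vector $y'=\sum_{i\in v}y_{h|i}$ satisfies $\|y'-f_k(x)\|\leqslant1/2$, so $y-y'\in B_Y$.

By Lemma~\ref{data}$(iii)$, $(iv)$ and the $c_0$ condition on the system, the node $h'=h\cat m$ has the following properties for all large $m$:
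\begin{enumerate}[label=(\alph*)]
\item $|\varphi_{h',i}(x)-\varphi_{h,i}(x)|\leqslant1/4$ for $1\leqslant i\leqslant k$,
\item $|\varphi_{h',k+1}(x)|=|x^*_{h'}(x)|\leqslant1$,
\item $N_t(x)\leqslant1$ for all $t\in\nn^{k+1}$ with $t>h'$.
\end{enumerate}
We fix such an $m$ for which also $\|y_{h'}-(y-y')\|<\eta$.

By Lemma~\ref{tensor}$(i)$, there exists $u_0\in U$ such that $\|u_0\|\leqslant2C$, $|Qu_0|_k=0$, and $Q(x+u_0)\in W_{k+1,v'}$. Let
\[
u=u_0+4u_{h'},\qquad x'=x+u.
\]
Then $u\in M$, $\|u\|\leqslant6C$, and $Qx'\in W_{k+1,v'}$. Moreover, $D_k(x,x')\leqslant4$, so
\[
d(\pi_k(x'),v')\leqslant4+3/2<6.
\]

We claim that $v'\in A_{k+1}(x')$. Let $1\leqslant i\leqslant k+1$. By Lemma~\ref{data}$(i)$, $(ii)$, and since $q(u_0)=0$, passing from $x$ to $x'$ increases $\varphi_{h',i}$ by $4$ and leaves $N_t$ unchanged for $t>h'|i$. For $i\in v$, recall that $\theta_{k+1,i}=\theta_{k,i}+2$. Using (a) and the positivity in \eqref{old}, we obtain
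\begin{align*}
\varphi_{h',i}(x')-\theta_{k+1,i}&\geqslant\varphi_{h,i}(x)-\theta_{k,i}+7/4\geqslant\mu_{h,i}(x)+7/4,\\
\theta_{k+1,i}-\sup_{t>h|i}N_t(x')&=\theta_{k,i}-\sup_{t>h|i}N_t(x)+2\geqslant\mu_{h,i}(x)+2.
\end{align*}
Therefore $\mu_{h',i}(x')\geqslant\lambda_i(a)+3/2\geqslant\lambda_i(v')$. For $i=k+1$, we have $\theta_{k+1,k+1}=2$, so (b) and (c) give $\mu_{h',k+1}(x')\geqslant1=\lambda_{k+1}(v')$. For all other $i$, $\lambda_i(v')=0$. This proves the claim. It also shows that $\nu_{k+1,i}(x')=h'|i$ for each $i\in v'$.

Lemma~\ref{steer}$(iii)$ now yields $\pi_{k+1}(x')=v'$. Hence
\[
f_{k+1}(x')=\sum_{i\in v'}y_{h'|i}=y'+y_{h'},
\]
which is at distance less than $\eta$ from $y$.
\end{proof}

\section{Extension to all scales}

A single system allows only $n$ steps. Since the constants above do not depend on $n$, we can pass from one system to a longer one while slowly discarding the contribution of the first. One further coordinate of $X$ serves to count the steps.

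\begin{proposition}\label{large}
Let $(\Sigma_\alpha)_{\alpha=0}^\infty$ be an independent collection in $X$, where $\Sigma_\alpha$ is a $(4^\alpha,C)$-system, and let $M$ be the linear span of all of their vectors. For any separable Banach space $Y$, there exists a $43C$-Lipschitz map $F:X\to Y$ with $F(0)=0$ and the following properties.
\begin{enumerate}
\item $F(x)$ depends only on the values at $x$ of the functionals of the systems $\Sigma_\alpha$.
\item For any $x\in X$ and $r\geqslant1$, the closure of $\{F(x+u):u\in M,\ \|u\|\leqslant400Cr\}$ contains $B(F(x),r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\alpha\geqslant1$, let $f_k^\alpha$, $0\leqslant k\leqslant4^\alpha$, be the maps associated with $\Sigma_\alpha$. Let $g_\alpha=f^\alpha_{4^\alpha}$ and $g_0=0$. Let $\tau_0=0$ and $\tau_\alpha=\tau_{\alpha-1}+4^\alpha$. For $j=\tau_{\alpha-1}+k$ with $0\leqslant k\leqslant4^\alpha$, define
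\[
G_j=f_k^\alpha+(1-4^{-\alpha}k)g_{\alpha-1}.
\]
At $j=\tau_\alpha$, both definitions give $g_\alpha$. By Theorem~\ref{upper}, $\|4^{-\alpha}g_{\alpha-1}(x)\|\leqslant1/4$, each $G_j$ is $30C$-Lipschitz, and $\|G_{j+1}(x)-G_j(x)\|\leqslant13$. Define $G_\tau$ for real $\tau\geqslant0$ by linear interpolation. Let $(e,e^*)$ be one of the biorthogonal pairs of $\Sigma_0$, and let
\[
F(x)=G_{|e^*(x)|}(x).
\]
Then $F$ is $43C$-Lipschitz, $F(0)=0$, and $(i)$ holds. By independence, adding a multiple of $e$ to $x$ does not change any $G_\tau(x)$.

Suppose first that $|e^*(x)|=j$ is an integer, say $j=\tau_{\alpha-1}+k$ with $0\leqslant k<4^\alpha$, and let $\|y\|\leqslant1/4$. By Theorem~\ref{lower}, there exists $u$ in the span of the vectors of $\Sigma_\alpha$, with $\|u\|\leqslant6C$, for which $f^\alpha_{k+1}(x+u)$ is as close as we wish to
\[
f_k^\alpha(x)+y+4^{-\alpha}g_{\alpha-1}(x).
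\]
By independence, $g_{\alpha-1}(x+u)=g_{\alpha-1}(x)$ and $e^*(u)=0$. Let $x'=x+u\pm e$, with the sign chosen so that $|e^*(x')|=j+1$. Then $x'-x\in M$, $\|x'-x\|\leqslant7C$, and $F(x')$ is as close as we wish to $F(x)+y$.

Now let $x$ be arbitrary, $r\geqslant1$, and $z\in B(F(x),r)$. Adding to $x$ a multiple of $e$ with norm at most $C$, we obtain $x_0$ such that $e^*(x_0)$ is an integer and $\|F(x_0)-F(x)\|\leqslant13$. Let $L=\lceil4(r+13)\rceil$, so that $L\leqslant57r$. Apply the preceding paragraph $L$ times with $y=(z-F(x_0))/L$. The resulting point has image as close as we wish to $z$. It differs from $x$ by a member of $M$ with norm at most $C+7CL\leqslant400Cr$.
\end{proof}

Small distances are handled by adding rescaled, independent copies of $F$.

\begin{theorem}\label{small}
Let $X$ satisfy the hypotheses of Proposition~\ref{systems}. There exists $K\geqslant1$ such that for any separable Banach space $Y$ and any summable sequence $(r_j)_{j=1}^\infty$ of positive numbers, there is a $K$-Lipschitz map $f:X\to Y$ satisfying
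\[
f(B(x,2Kr))\supset B(f(x),2^{-j}r)\qquad\text{for all }x\in X,\ j\in\nn,\ r\geqslant r_j.
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{systems}, there is an independent collection $(\Sigma_{j,\alpha})_{j\geqslant1,\alpha\geqslant0}$ in which $\Sigma_{j,\alpha}$ is a $(4^\alpha,C)$-system. Let $F_j$ and $M_j$ be obtained from $(\Sigma_{j,\alpha})_{\alpha\geqslant0}$ by Proposition~\ref{large}. Let $K=400C$ and
\[
f(x)=\sum_{j=1}^\infty2^{-j}r_jF_j(x/r_j).
\]
Since $F_j(0)=0$, the series converges, and $f$ is $43C$-Lipschitz. Adding a member of $M_j$ to $x$ changes only the $j^{th}$ term. Hence Proposition~\ref{large}$(ii)$ gives
\begin{equation}\label{almost}
\overline{f(B(x,Kr))}\supset B(f(x),2^{-j}r)\qquad(x\in X,\ j\in\nn,\ r\geqslant r_j).
\end{equation}

Fix $x$, $j$, $r\geqslant r_j$, and $y\in B(f(x),2^{-j}r)$. Choose $l$ with $\sum_{i\geqslant l}r_i\leqslant r$. By \eqref{almost}, there exists $x_l\in B(x,Kr)$ such that $\|f(x_l)-y\|\leqslant2^{-l}r_l$. Using \eqref{almost} repeatedly, choose $x_{i+1}\in B(x_i,Kr_i)$ for $i\geqslant l$ such that $\|f(x_{i+1})-y\|\leqslant2^{-i-1}r_{i+1}$. The sequence $(x_i)$ converges to a point of $B(x,2Kr)$ whose image is $y$.
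\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{m1}]
Let $K$ be as in Theorem~\ref{small}. Choose $0<r_j\leqslant2^{-j}$ such that $\kappa(2Kr_j)\leqslant2^{-j}$, and let $f$ be the corresponding map. Given $r>0$, let $j$ be the least positive integer with $r\geqslant2Kr_j$. Then $\kappa(r)\leqslant2^{1-j}$. For $j=1$ this holds because $\kappa\leqslant1$, and for $j>1$ it holds because $r<2Kr_{j-1}$. Therefore
\[
f(B(x,r))\supset B\Bigl(f(x),\frac{2^{-j}r}{2K}\Bigr)\supset B\Bigl(f(x),\frac{\kappa(r)r}{4K}\Bigr),
\]
and $4Kf$ is the required map.

It remains to check the hypotheses for the three spaces named in the theorem. The space $c_0$ has trivial type. Any weak neighborhood of a point of $B_{c_0}$ contains the two points obtained by replacing a sufficiently distant coordinate with $1$ and with $-1$. Thus $s_1(B_{c_0})=B_{c_0}$, and $Sz_w(c_0)>\omega$.

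Tsirelson's original space $T$ \cite{T} is reflexive and has a normalized unconditional basis $(e_i)$ such that $e_{i_1},\ldots,e_{i_m}$ is $2$-equivalent to the basis of $\ell_\infty^m$ whenever $m\leqslant i_1<\ldots<i_m$. Hence $T$ and $T^*$ have trivial type. The basis is weakly null, so downward induction on $k\leqslant m$ shows that $\frac12(e_{i_1}+\ldots+e_{i_k})\in s_{1/3}^{m-k}(B_T)$ whenever $m\leqslant i_1<\ldots<i_k$. This gives $Sz_w(T)>\omega$ and $Sz(T^*)>\omega$.
\end{proof}

\begin{rem}
The Lipschitz constant obtained in Theorem~\ref{m1} depends only on $X$. If $\kappa(r)=1$ for $r\geqslant1$, the map is co-Lipschitz at all distances at least $1$. It is then also a coarse quotient map in the sense of \cite{Z}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{m2}]
We use two known results about a separable Banach space $X$. First, $X$ admits an equivalent norm with property $(\beta)$ if and only if it is reflexive, $Sz(X)\leqslant\omega$, and $Sz(X^*)\leqslant\omega$ \cite{DKLR}. Second, if $X$ admits such a norm, then so does every Banach space which is a uniform quotient of $X$ \cite{DKR}.

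Clearly $(i)$ implies $(ii)$, and the two results just quoted show that $(ii)$ implies $(iii)$.

Assume $(iii)$. If $X$ is reflexive, then $(iv)$ follows from \cite{DKLR}. A non-reflexive Banach lattice contains an isomorph of $c_0$ or of $\ell_1$ \cite[Theorem 1.c.5]{LT}. In the first case $Sz_w(X)>\omega$, and in the second case $Sz(X)>\omega$.

Assume $(iv)$. Then $X$ is not superreflexive. A Banach lattice with non-trivial type is superreflexive \cite[Section 1.f]{LT}, so $X$ has trivial type under either of our hypotheses. Theorem~\ref{m1} gives $(i)$.
\end{proof}

\begin{rem}
Theorem~\ref{m2} applies to every space with an unconditional basis. It also shows that trivial type alone is not sufficient in Theorem~\ref{m1}. Indeed, $(\bigoplus_m\ell_1^m)_{\ell_2}$ is reflexive, and both it and its dual have Szlenk index $\omega$.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{m3}]
By associativity, we may assume that $N=3$. By Dvoretzky's theorem, an injective tensor product of two infinite dimensional spaces contains the spaces $\ell_\infty^m$ uniformly; see the proof of \cite[Corollary 5.5]{CD}. Since $E^*\tim_\ee F^*$ is a subspace of $(E\tim_\pi F)^*$, both of our products have trivial type.

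The projective product has Szlenk index greater than $\omega$ by \cite[Corollary 5.7$(i)$]{CD}. For the injective product $X$, \cite[Lemma 5.3$(ii)$ and Corollary 5.5$(ii)$]{CD} provide a weakly null collection $(v_t)$, indexed by a tree of rank $\omega$, such that $\|v_t\|>1/6$ and $\|\sum_{r\preceq t}v_r\|\leqslant1$ for all $t$. By induction on $m$, the sum $\sum_{r\preceq t}v_r$ belongs to $s^m_{1/6}(B_X)$ whenever $t$ belongs to the $m^{th}$ derivative of the tree. Hence $Sz_w(X)>\omega$. Theorem~\ref{m1} applies to both products.
\end{proof}

We close by comparing with the linear theory. For $m<n$, the main theorem of \cite{CD} says that $\tim_\pi^nc_0$ does not embed into any linear quotient of $\tim_\pi^mc_0$. The proof rests on the Szlenk index and its refinements $\mathfrak{A}_{N,p}$. Since $c_0$ has all of the properties $\mathfrak{A}_{N,p}$ and is a linear quotient of each of its projective tensor powers, Theorem~\ref{m1} has the following consequence.

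\begin{corollary}
For all $m,n\in\nn$, $\tim_\pi^nc_0$ is a uniform quotient of $\tim_\pi^mc_0$. None of the following passes to uniform quotients: embeddability into $c_0$, any of the properties $\mathfrak{A}_{N,p}$, or the condition $Sz(X)\leqslant\xi$ for an infinite ordinal $\xi$.
\end{corollary}

\end{document}
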